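\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\RP}{{\bf R}P^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}

\title{Expanding groups of diffeomorphisms of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{proposition}[prop]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\begin{document}

\begin{abstract}
We prove that a group of smooth diffeomorphisms of a closed \(n\)-manifold which is discrete on triples of points, and expanding with rates pinched in the ratio \(2n/(2n-1)\), is smoothly conjugate to a uniform lattice of M\"obius transformations of \({\bf S}^n\). We also prove that the uniform lattices of all rank one symmetric spaces other than the hyperbolic plane act in a locally rigid way on the sphere at infinity.
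\end{abstract}

\maketitle

\section{Introduction}

On the circle, discreteness and expansion leave no room for exotic examples. Deroin \cite{De} proved that an expanding, locally discrete, finitely generated group of analytic circle diffeomorphisms is a uniform Fuchsian group, up to analytic conjugacy and finite covering. He first shows that the group is hyperbolic and that the circle covers its boundary. The rigidity theory of Ghys \cite{Gh} then supplies an invariant projective structure. In higher dimension, the global rigidity theorems we know of take an invariant structure as a hypothesis: a bounded conformal structure in \cite{Su1, Tu} and in their smooth counterparts \cite{Sa, Fa}, a contact form in the work on Anosov flows with smooth foliations \cite{Ka1, BFL}.

Our purpose is to produce the invariant structure from the differentiability of the action, in every dimension, and without knowing the abstract group in advance. Write \(m(L)=\norm{L^{-1}}^{-1}\) for the least stretching of a linear map \(L\). The main result (Corollary \ref{c: classification}) is the following.

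\vspace{0.2cm}

\emph{Let \(S\) be a closed connected \(n\)-manifold, and let \(G\subset \mathrm{Diff}^\infty(S)\) act properly discontinuously on triples of distinct points. Assume that for every \(x\in S\) there is \(g\in G\) with}
\begin{equation}\label{eq: pinching}
\norm{Dg(x)} < m(Dg(x))^{\frac{2n}{2n-1}}.
\end{equation}
\emph{Then a smooth diffeomorphism \(S\to{\bf S}^n\), which is analytic if the action is, conjugates \(G\) to a uniform lattice of the M\"obius group.}

\vspace{0.2cm}

Condition \eqref{eq: pinching} is open in the \(C^1\) topology, and for \(n=1\) it is the expanding property of \cite{De}. Some pinching is necessary, since complex hyperbolic lattices satisfy \eqref{eq: pinching} with any exponent larger than \(2\). We do not know the optimal exponent. Discreteness on triples cannot be weakened to local discreteness, because of the uniform lattices of \(\mathrm{PGL}_{n+1}({\bf R})\) acting on \({\bf R}P^n\).

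For the lattices excluded by the pinching we prove a local statement (Corollary \ref{c: local}).

\vspace{0.2cm}

\emph{Let \(\Gamma\) be a uniform lattice of isometries of a real, complex, quaternionic or octonionic hyperbolic space of real dimension at least \(3\). Every smooth action of \(\Gamma\) on the sphere at infinity which is \(C^{10}\)-close to the standard one is smoothly conjugate to it.}

\vspace{0.2cm}

In higher rank, local rigidity of boundary actions is due to Kanai \cite{Ka2} and Katok--Spatzier \cite{KS}. For real hyperbolic lattices see Kanai \cite{Ka3} and Yue \cite{Yu}; the latter also has partial results for the other rank one groups (see the survey \cite{Fi}). To our knowledge the complex, quaternionic and octonionic cases are new.

The classification is obtained by constructing the circles of M\"obius geometry. Every \(y\in S\) determines an affine structure on \(S\setminus\{y\}\), whose dependence on \(y\) is a priori only H\"older. Fix a tangent vector, and consider the curvature of the affine line tangent to it as a function of \(y\). We find a level set of this function which is cohomologically non trivial and metrically thin. Along it the whole line is constant, and this forces the line to close up smoothly. The principle that a term of third order varies too slowly to vary at all comes from Ghys' use of the Schwarzian derivative. The slicing is inspired by the theory of Cantor manifolds \cite{HW} and by Gromov's study of H\"older maps \cite{Gr}. The local statement follows the scheme of Weil and Hamilton described in \cite{Fi}, and uses a reduction to nilpotent Lie algebra cohomology in the spirit of Bunke--Olbrich \cite{BO}.

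\vspace{0.3cm}

{\bf Organisation of the paper.} Sections \ref{s: ggt} and \ref{s: expanding} turn the hypotheses into estimates along geodesic rays, and section \ref{s: affine} builds the affine structures. The circles are constructed in section \ref{s: circles}, which is the heart of the paper. The classification is deduced in sections \ref{s: qc} and \ref{s: rigidity}. Sections \ref{s: renormalization} to \ref{s: local} deal with local rigidity.

\section{Index of notations}

We write \(a\lesssim b\) if \(a/b\) is bounded, and \(a\asymp b\) if \(a\lesssim b\lesssim a\).

\begin{itemize}
\item \(S\) closed connected Riemannian \(n\)-manifold, \(d\) its distance, \(\nabla\) its connection
\item \(m(L)\) least stretching of \(L\); the ratio \(\norm{L}/m(L)\) is its dilatation
\item \(|g|\) word length of \(g\in G\)
\item \(\kappa\) pinching constant, \(1<\kappa<2n/(2n-1)\)
\item \(\nabla^y\) flat connection on \(S\setminus\{y\}\), \(\exp_x^y\) its exponential map at \(x\)
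\item \(X\) rank one symmetric space, \(\Gamma\) uniform lattice of isometries of \(X\)
\item \((\mathcal C^k,\delta)\) cochains of \(\Gamma\) with values in smooth vector fields
\end{itemize}

\section{Preliminaries of geometric group theory}\label{s: ggt}

A group \(G\) of homeomorphisms of \(S\) is {\bf discrete on triples} if it acts properly discontinuously on the space of triples of distinct points. Equivalently, every sequence of distinct elements has a subsequence converging to a constant \(a\), locally uniformly outside some point \(b\). A point \(x\) is {\bf conical} if there is such a sequence with \(b=x\), for which the images of \(x\) stay away from \(a\). By Bowditch's theorem \cite{Bo}, if every point is conical, then the action on triples is cocompact, \(G\) is hyperbolic, and \(S\) is equivariantly homeomorphic to \(\partial G\). In particular the action is minimal.

In this situation we give \(G\) the distance \(|g^{-1}h|\). A {\bf ray to} \(x\in S\) is a geodesic ray \((g_i)_{i\geq0}\) from the identity \(e\) to \(x\). Quasi-geodesics stay at a bounded distance from geodesics with the same endpoints. Two points of \(S\) are at a distance bounded from below exactly when the geodesics joining them pass at a bounded distance from \(e\).

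\begin{lemma}\label{l: separation}
Given \(\varepsilon>0\) there are \(R,\varepsilon'>0\) with the following property. If \(g\) lies on a ray to \(y\) and \(d(z,y)\geq\varepsilon\), then \(d(g^{-1}z,g^{-1}y)\geq \varepsilon'\), and \(g^{-1}\) is within distance \(R\) of a ray to \(g^{-1}z\).
\end{lemma}

\begin{proof}
The union of the ray to \(y\) and of a ray to \(z\) is a quasi-geodesic, with constants depending only on \(\varepsilon\). Translate it by \(g^{-1}\).
\end{proof}

\section{Pinched expanding property}\label{s: expanding}

\begin{definition}
A subgroup \(G\subset\mathrm{Diff}^\infty(S)\) is {\bf\emph{pinched expanding}} if for every \(x\in S\) some \(g\in G\) satisfies \eqref{eq: pinching}.
\end{definition}

Up to the end of section \ref{s: rigidity}, \(G\) is pinched expanding and discrete on triples.

\begin{lemma}\label{l: expansion}
Every point of \(S\) is conical. Moreover, there are \(\lambda>1\) and \(1<\kappa<\frac{2n}{2n-1}\) such that, if \(g\) is within distance \(R\) of a ray to \(x\), then \(L=Dg^{-1}(x)\) satisfies
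\[ m(L)\gtrsim \lambda^{|g|},\qquad \norm{L}\lesssim m(L)^\kappa, \]
with constants depending only on \(R\).
\end{lemma}

\begin{proof}
Inequality \eqref{eq: pinching} implies \(m(Dg(x))>1\). By compactness there are \(r>0\), \(\lambda_0>1\), a number \(\kappa\) as above and a finite set \(\Sigma\subset G\) such that, on each ball of radius \(r\), some \(s\in\Sigma\) satisfies \(m(Ds)\geq\lambda_0\) and \(\norm{Ds}\leq m(Ds)^\kappa\). As in \cite{De}, form a line of expansion \(E_i=s_i\cdots s_1\) at \(x\), where \(s_{i+1}\) is attached to the ball \(B(E_ix,r)\). Then
\[ m(DE_i(x))\geq\lambda_0^i,\qquad \norm{DE_i(x)}\leq m(DE_i(x))^\kappa,\]
and \(E_i^{-1}\) sends \(B(E_ix,r)\) into \(B(x,\lambda_0^{-i}r)\). Hence for \(z\neq x\) we have \(d(E_iz,E_ix)\geq r\) for large \(i\), which shows that \(x\) is conical.

For \(j>i\), the element \(E_jE_i^{-1}\) expands by at least \(\lambda_0^{j-i}\) at \(E_ix\), so its length is \(\gtrsim j-i\). Thus \((E_i^{-1})\) is a quasi-geodesic with uniform constants. Its endpoint is \(x\), because it shrinks balls of radius \(r\) to \(x\). So \(g\) is at a bounded distance from some \(E_i^{-1}\), and the estimates follow.
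\end{proof}

\section{Affine structures on the complements of points}\label{s: affine}

Let \((g_i)\) be a ray to \(y\), and \(w_i=g_i^{-1}\). By Lemmas \ref{l: separation} and \ref{l: expansion}, on the set \(\{z: d(z,y)\geq\varepsilon\}\) we have
\begin{equation}\label{eq: contraction}
\norm{Dw_i}\lesssim\lambda^{-i},\qquad m(Dw_i)\gtrsim\norm{Dw_i}^\kappa ,
\end{equation}
with constants depending only on \(\varepsilon\). If \(T\) is a tensor with \(k\) covariant indices and one contravariant index, this gives
\begin{equation}\label{eq: tensor}
|w_i^*T|\lesssim \norm{Dw_i}^{k-\kappa}\, |T|\circ w_i .
\end{equation}
The next statement is a version of the classical non stationary linearization, see \cite{GK}.

\begin{proposition}\label{p: affine}
The connections \(w_i^*\nabla\) converge in \(C^\infty_{loc}(S\setminus\{y\})\) to a flat torsion free connection \(\nabla^y\). It depends only on \(y\), continuously in the \(C^\infty_{loc}\) topology, and \(g^*\nabla^{gy}=\nabla^y\) for \(g\in G\). For \(x\neq y\), the map \(\exp_x^y:T_xS\to S\setminus\{y\}\) is an affine diffeomorphism.
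\end{proposition}

\begin{proof}
Put \(\nabla_i=w_i^*\nabla\). For some generator \(s\) we have \(\nabla_{i+1}-\nabla_i=w_i^*(s^*\nabla-\nabla)\). By \eqref{eq: tensor}, the \(k\)-th \(\nabla_i\)-covariant derivative of this tensor is \(\lesssim\norm{Dw_i}^{k+2-\kappa}\). In a chart, it differs from the ordinary \(k\)-th derivative by terms involving only derivatives of order \(<k\) of the tensor and of \(\nabla_i\). Since \(\kappa<2\), induction on \(k\) shows that \(\nabla_i\) converges exponentially fast in every \(C^k\) norm on \(\{d(\cdot,y)\geq\varepsilon\}\), uniformly in \(y\) and in the ray.

By the same estimate, the limit is unchanged if \((g_i)\) is replaced by a sequence at bounded distance. This gives independence of the ray, and equivariance. Continuity holds because rays to points tending to \(y\) subconverge to a ray to \(y\). The curvature of \(\nabla_i\) is \(\lesssim\norm{Dw_i}^{3-\kappa}\), so \(\nabla^y\) is flat.

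The points \(x_i=w_ix\) and \(y_i=w_iy\) stay apart. So \(\exp_{x_i}^{y_i}\) embeds a ball of fixed radius onto a set containing a ball of fixed radius around \(x_i\). Now
\[ w_i\circ\exp_x^y=\exp_{x_i}^{y_i}\circ Dw_i(x).\]
As \(Dw_i(x)\to0\), the map \(\exp_x^y\) is everywhere defined and is an injective local diffeomorphism. It is onto, because \eqref{eq: contraction} gives \(d(w_iz,x_i)\to0\) for every \(z\neq y\).
\end{proof}

\begin{remark}\label{r: distortion}
The map \(Dw_i\) intertwines the parallel transports of \(\nabla_i\) and \(\nabla\), and the \(\nabla_i\) are uniformly bounded away from \(y\). Hence the singular values of \(Dw_i\) vary by a bounded factor along paths of bounded length that stay away from \(y\).
\end{remark}

\begin{remark}\label{r: proper}
By invariance of domain, \((y,\xi)\mapsto(y,\exp_x^y\xi)\) is a homeomorphism onto \(\{(y,z): y\neq x,\ z\neq y\}\). So \(\exp_x^y\xi\to y\) as \(\xi\to\infty\), locally uniformly in \(y\neq x\).
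\end{remark}

\section{Construction of circles}\label{s: circles}

\begin{definition}
A {\bf\emph{circle}} is a smooth embedding \(c:\RP\to S\) such that, for every \(a\in\RP\), the restriction of \(c\) to the affine line \(\RP\setminus\{a\}\) is a geodesic of \(\nabla^{c(a)}\).
\end{definition}

\begin{proposition}\label{p: circles}
For every \(x\in S\) and every non zero \(u\in T_xS\), there is a circle with \(c(0)=x\) and \(c'(0)=u\).
\end{proposition}

\begin{proof}
For \(y\neq x\) write
\[ (\nabla^y-\nabla)_x(u,u)=f(y)+\beta(y)u,\qquad f(y)\in u^\perp\simeq{\bf R}^{n-1}.\]
Put \(p(y)=2/\beta(y)\in\RP\setminus\{0\}\), and define \(c_y:\RP\to S\) by
\[ c_y(t)=\exp_x^y\Big(\frac{t\,u}{1-\beta(y)t/2}\Big),\qquad c_y(p(y))=y .\]
Each \(c_y\) is injective, and \(c_y(t)\) is continuous in \((y,t)\) by Remark \ref{r: proper}. We look for a large set of points \(y\) that give the same curve \(c_y\).

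Choose a ray to each \(y\neq x\). For \(s=2^{-j}\), let \(g_s(y)\) be the first element \(g\) of this ray with \(\norm{Dg^{-1}(x)}\leq s\). Then \(\norm{Dg^{-1}(x)}\asymp s\). We call the fibres of \(g_s\) the {\bf \(s\)-cells}. Their diameters tend to \(0\) with \(s\), since \(|g_s(y)|\to\infty\) uniformly. In the first two claims, \(Y\) is a compact subset of \(S\setminus\{x\}\), on which the constants may depend.

\vspace{0.2cm}

\noindent{\bf Claim 1 --} \textit{The number of \(s\)-cells meeting \(Y\) is \(\lesssim s^{-1-(n-1)\kappa}\).}

\begin{proof}
Fix a small closed ball \(B\) around \(x\), disjoint from \(Y\). Let \(w=g_s(y)^{-1}\) with \(y\in Y\). By Remark \ref{r: distortion} and \eqref{eq: contraction}, we have \(\norm{Dw}\asymp s\) and \(m(Dw)\gtrsim s^\kappa\) on \(B\). So \(wB\) has volume \(\gtrsim s^{1+(n-1)\kappa}\).

It remains to see that a point \(z\) lies in boundedly many of the sets \(wB\). Let \((h_i)\) be a ray to \(z\). If \(z\in wB\), then by Lemma \ref{l: separation} the element \(w\) is at a bounded distance from some \(h_i\), and \(m(Dh_i^{-1}(z))\asymp 1/s\). Lemma \ref{l: expansion} gives \(m(Dh_j^{-1}(z))\gtrsim\lambda^{j-i}m(Dh_i^{-1}(z))\) for \(j>i\), so only boundedly many indices \(i\) are possible.
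\end{proof}

\noindent{\bf Claim 2 --} \textit{Let \(s\) be small, and let \(y,y'\in Y\) lie in the same \(s\)-cell. For bounded \(\xi\in T_xS\),}
\[ |f(y)-f(y')|+d(\exp_x^y\xi,\exp_x^{y'}\xi)\lesssim s^{2-\kappa}.\]
\textit{If moreover \(f(y)=f(y')\), then for \(t\) bounded away from \(p(y)\) in \(\RP\),}
\[ d(c_y(t),c_{y'}(t))\lesssim s^{3-\kappa}.\]

\begin{proof}
We work on a large fixed ball of \(T_xS\), in the affine chart \(\exp_x^y\). With \(w=g_s(y)^{-1}\),
\[ T:=\nabla^{y'}-\nabla^y=w^*(\nabla^{wy'}-\nabla^{wy}).\]
On our ball \(\norm{Dw}\asymp s\), and by Lemma \ref{l: separation} its image under \(w\) stays away from \(wy\) and \(wy'\). So \eqref{eq: tensor} gives
\[ |T|\lesssim s^{2-\kappa},\qquad |\nabla^yT|\lesssim s^{3-\kappa}.\]
The geodesics of \(\nabla^{y'}\) solve \(\ddot\xi=-T_\xi(\dot\xi,\dot\xi)\), and the first assertion follows.

Suppose that \(f(y)=f(y')\). Then \(T_0(u,u)=bu\) with \(b=\beta(y')-\beta(y)\). Applying \(Dw\) yields \(|b|\,|Dw(u)|\lesssim|Dw(u)|^2\), so \(|b|\lesssim s\). Consequently the curve \(tu/(1+bt/2)\) solves the geodesic equation of \(\nabla^{y'}\) up to an error \(O(b^2+s^{3-\kappa})=O(s^{3-\kappa})\). By Gronwall's lemma, for bounded \(t\),
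\[ d\Big(\exp_x^{y'}(tu),\ \exp_x^y\frac{tu}{1+bt/2}\Big)\lesssim s^{3-\kappa}.\]
Substituting \(t/(1-\beta(y')t/2)\) for \(t\) gives the second assertion.
\end{proof}

Say that \(Z\subset S\setminus\{x\}\) has {\bf size at most \(D\)} if, for every compact \(Y\) and every \(D'>D\), the number of \(s\)-cells meeting \(Z\cap Y\) is \(O(s^{-D'})\). Below, \(H^*_c\) denotes \v Cech cohomology with compact supports and coefficients in \({\bf Z}/2\).

\vspace{0.2cm}

\noindent{\bf Claim 3 --} \textit{There is a connected closed subset \(Z\) of \(S\setminus\{x\}\), of size at most \(D\) for some \(D<3-\kappa\), such that \(H^1_c(Z)\neq0\) and \(f\) is constant on \(Z\).}

\begin{proof}
Call a continuous function \(\psi:S\setminus\{x\}\to{\bf R}\) \emph{admissible} if, for every compact \(Y\), its oscillation on the intersection of \(Y\) with any \(s\)-cell is \(O(s^{2-\kappa})\). By Claim 2, the coordinates of \(f\) are admissible. So is any smooth function of \(\exp_x^y\xi\), for fixed \(\xi\). These last functions separate the points \(y\), by Remark \ref{r: proper}.

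Let \(Z\) have size at most \(D\), and let \(\psi\) be admissible. The number of \(s\)-cells meeting \(Z\cap Y\cap\psi^{-1}(a)\) is bounded by a function of \(a\) whose integral is \(O(s^{2-\kappa-D'})\), for every \(D'>D\). By the Borel--Cantelli lemma, \(Z\cap\psi^{-1}(a)\) has size at most \(D-(2-\kappa)\) for almost every \(a\).

Next, let \(Z\) be closed, and let \(\zeta\in H^k_c(Z)\) be non zero, with \(k\geq1\). By continuity of \v Cech cohomology and Zorn's lemma, we may shrink \(Z\) so that \(\zeta\) remains non zero but vanishes on every proper closed subset. If \(Z\) is then the union of two proper closed subsets, the Mayer--Vietoris sequence shows that their intersection has \(H^{k-1}_c\neq0\). Thus \(Z\) is connected, and \(H_c^{k-1}(Z\cap\psi^{-1}(a))\neq0\) for every \(a\) in the interior of the interval \(\psi(Z)\).

Start from \(S\setminus\{x\}\simeq{\bf R}^n\), which has \(H^n_c\neq0\), and perform \(n-1\) steps. At step \(j\), shrink the current set as above. Take for \(\psi\) the \(j\)-th coordinate of \(f\) if it is not constant on this set, and otherwise any admissible function which is not constant on it. Then pass to a typical level of \(\psi\). After the last step, shrink once more. The resulting set is connected, has \(H^1_c\neq0\), and \(f\) is constant on it. By Claim 1 its size is at most
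\[ D=1+(n-1)\kappa-(n-1)(2-\kappa).\]
The inequality \(D<3-\kappa\) is equivalent to \(\kappa<2n/(2n-1)\).
\end{proof}

\noindent{\bf Claim 4 --} \textit{The curve \(c_y\) does not depend on \(y\in Z\).}

\begin{proof}
Fix \(t\), and put \(e_t(y)=c_y(t)\). Let \(L\subset Z\) be compact, with \(t\notin p(L)\). By Claims 2 and 3, \(e_t(L)\) is covered by \(O(s^{-D'})\) sets of diameter \(O(s^{3-\kappa})\), where \(D'<3-\kappa\). So \(e_t(L)\) has zero length, and is totally disconnected.

It follows that \(p\) is not constant on any continuum \(L\subset Z\) with more than one point. Otherwise \(c_y(t)\) would be independent of \(y\in L\) for all \(t\) but one, hence for all \(t\), and so would be \(y=c_y(p(y))\).

On \(Z\cap p^{-1}(t)\) the map \(e_t\) is the identity. Therefore \(e_t(Z)\) is a countable union of totally disconnected compact sets. By the sum theorem \cite[Chapter II]{HW}, it has topological dimension zero. Being connected, it is a point.
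\end{proof}

Let \(c\) be this common curve. Since \(c(p(y))=y\) for \(y\in Z\), the set \(Z\) is a closed connected subset of the line \(c(\RP\setminus\{0\})\). As \(H^1_c(Z)\neq0\), it is the whole line. Hence, for every \(a\neq0\), the curve \(t\mapsto c(a+1/t)\) is a geodesic of \(\nabla^{c(a)}\) (read \(t\mapsto c(t)\) if \(a=\infty\)). In particular \(c\) is a smooth embedding. The case \(a=0\) follows from the continuity of \(y\mapsto\nabla^y\).
\end{proof}

\section{The group \(G\) is uniformly quasiconformal}\label{s: qc}

\begin{proposition}\label{p: qc}
The dilatation of \(Dg(x)\) is bounded, independently of \(g\in G\) and \(x\in S\).
\end{proposition}

\begin{proof}
Fix \(x\), a point \(o\neq x\) and a ray \((g_i)\) to \(x\). Put
\begin{equation}\label{eq: notation}
w_i=g_i^{-1},\quad x_i=w_ix,\quad o_i=w_io,\quad A_i=Dw_i(o),\quad B_i=Dw_i(x).
\end{equation}
Both \(A_i\) and \(B_i^{-1}\) tend to \(0\) and satisfy \(\norm{\cdot}^\kappa\lesssim m(\cdot)\). Consider the change of affine charts
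\[\tau=(\exp_x^o)^{-1}\circ\exp_o^x: T_oS\setminus\{0\}\to T_xS\setminus\{0\},\]
and the analogous map \(\tau_i\) for the pair \((x_i,o_i)\). We have \(\tau_i\circ A_i=B_i\circ\tau\). The \(\tau_i\) lie in a compact family, since \(x_i\) and \(o_i\) stay apart. Hence \(|A_i\xi|\asymp1\) implies
\begin{equation}\label{eq: inversion}
|B_i\tau(\xi)|\asymp1,\qquad \norm{A_i}\lesssim|\xi|^{-1/\kappa},\qquad \norm{B_i^{-1}}\lesssim|\tau(\xi)|^{1/\kappa}.
\end{equation}
Say that non zero vectors \(u\in T_xS\) and \(v\in T_oS\) are {\bf related} if, for some \(q\in T_oS\),
\[ \tau(q+tv)=u/t+O(t^{-2})\qquad (t\to+\infty).\]
Every \(u\neq0\) is related to some \(v\). Indeed, if \(c\) is given by Proposition \ref{p: circles}, then \(c(1/t)\) is a geodesic of \(\nabla^x\), so it has the form \(\exp_o^x(q+tv)\).

\vspace{0.2cm}

\noindent{\bf Claim 1 --} \textit{If \(u\) and \(v\) are related, then \(|A_iv|\,|B_iu|\asymp1\) as \(i\to\infty\).}

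\begin{proof}
Apply \eqref{eq: inversion} to \(\xi=q+tv\) with \(t=1/|A_iv|\). We get \(|B_i(u/t+O(t^{-2}))|\asymp1\). In particular \(m(B_i)\lesssim t\), so \(\norm{B_i}\lesssim t^\kappa=o(t^2)\). Thus \(|B_iu|\asymp t\).
\end{proof}

\noindent{\bf Claim 2 --} \textit{If \(V\) is a proper linear subspace of \(T_oS\), the set of vectors related to an element of \(V\) has measure zero in \(T_xS\).}

\begin{proof}
It suffices to treat, for each integer \(k\), the related pairs with \(1/k\leq|u|,|v|\leq k\), \(|q|\leq k\), and \(|\tau(q+tv)-u/t|\leq k/t^2\) for \(t\geq k\). Take two such pairs, and a large \(t\) with \(t|v-v'|\leq1\). The points \(\xi=q+tv\) and \(\xi'=q'+tv'\) are at a bounded distance from each other. Choose \(i\) with \(|A_i\xi|\asymp1\). Writing \(\tau=B_i^{-1}\tau_iA_i\), we deduce from \eqref{eq: inversion} that
\[ |\tau(\xi)-\tau(\xi')|\lesssim\norm{B_i^{-1}}\norm{A_i}\lesssim t^{-2/\kappa}.\]
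Hence \(|u-u'|\lesssim t^{1-2/\kappa}\). So \(u\) is a H\"older function of \(v\), with exponent \(2/\kappa-1>(n-1)/n\). Such a function sends subsets of \(V\) to sets of Hausdorff dimension less than \(n\).
\end{proof}

\noindent{\bf Claim 3 --} \textit{The dilatations of the \(B_i\) are bounded.}

\begin{proof}
Otherwise, along a subsequence, \(B_i/\norm{B_i}\) tends to a non zero singular map \(B\). Let \(V\) be the subspace of vectors \(v\) for which \(|A_iv|\norm{B_i}\) is bounded along this subsequence. By Claim 1, for a related pair, \(v\in V\) if and only if \(Bu\neq0\). Since \(\ker B\neq0\), the subspace \(V\) is proper. But every \(u\notin\ker B\) is related to an element of \(V\), which contradicts Claim 2.
\end{proof}

Let \(F_k\) be the set of points \(x\) admitting a ray along which all the \(Dg_i^{-1}(x)\) have dilatation at most \(k\). These sets are closed, and they cover \(S\) by Claim 3. So one of them has non empty interior, and by minimality finitely many of its translates cover \(S\). Each translate is contained in some \(F_{k'}\). Hence the bound of Claim 3 is uniform in \(x\).

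Finally, given \(g\) and \(x\), let \(h\) be a centre of the triangle \((e,g,x)\). Then \(h\) is at a bounded distance from a ray to \(x\), and \(g^{-1}h\) is at a bounded distance from a ray to \(g^{-1}x\). So both factors of \(Dg^{-1}(x)=D(g^{-1}h)(h^{-1}x)\circ Dh^{-1}(x)\) have bounded dilatation.
\end{proof}

\section{Differentiable rigidity}\label{s: rigidity}

\begin{corollary}\label{c: classification}
Let \(S\) be a closed connected manifold of dimension \(n\geq1\). A subgroup of \(\mathrm{Diff}^\infty(S)\) which is pinched expanding and discrete on triples is conjugate, by a smooth diffeomorphism \(h:S\to{\bf S}^n\), to a uniform lattice of the M\"obius group. If the action is analytic, so is \(h\).
\end{corollary}

\begin{proof}
It suffices to conjugate \(G\) into the M\"obius group: the image acts properly and cocompactly on triples, so it is a uniform lattice. If \(n=1\), a circle is a diffeomorphism \(\RP\to S\), and the equivariance of the \(\nabla^y\) says that \(G\) acts projectively in this coordinate.

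Let \(n\geq2\). With the notation \eqref{eq: notation}, the chart
\[(\exp_o^x)^{-1}=A_i^{-1}\circ(\exp_{o_i}^{x_i})^{-1}\circ w_i\]
has bounded dilatation, by Proposition \ref{p: qc} and because \(d(w_iz,o_i)\to0\) for every \(z\neq x\). It therefore conjugates \(G\) to a uniformly quasiconformal group of \({\bf R}^n\cup\{\infty\}\). By Tukia's theorem \cite{Tu}, such a group, when cocompact on triples, is quasiconformally conjugate to a group of M\"obius transformations. We obtain a conjugacy \(h:S\to{\bf S}^n\) which has an invertible derivative almost everywhere.

Now use \eqref{eq: notation} at a point \(x\) where this derivative exists. Choose M\"obius transformations \(\sigma_i\), in a compact set, sending \(h(x_i)\) to \(0\) and \(h(o_i)\) to \(\infty\). The homeomorphisms \(h_i=\sigma_i\circ h\circ\exp_{x_i}^{o_i}\) subconverge to a homeomorphism \(h_\infty=\sigma_\infty\circ h\circ\exp_{x_\infty}^{o_\infty}\). By equivariance, \(h_i=C_i\circ h_0\circ B_i^{-1}\) for linear similarities \(C_i\). Thus, on bounded sets,
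\[ h_i=C_i\, Dh_0(0)\, B_i^{-1}+o\big(\norm{C_i}\norm{B_i^{-1}}\big).\]
The linear term has bounded dilatation, so the boundedness of the \(h_i\) forces \(\norm{C_i}\norm{B_i^{-1}}\) to be bounded. Hence \(h_\infty\) is linear, and \(h\) is a smooth diffeomorphism outside \(o_\infty\). By equivariance it is one everywhere.

Suppose that the action is analytic. Near the attracting fixed point of a loxodromic element, \(h\) conjugates two analytic contractions. By the Poincar\'e--Dulac theorem its Taylor series converges, and a smooth conjugacy between contractions is determined by its Taylor series. So \(h\) is analytic near this point, and everywhere by minimality.
\end{proof}

\section{Renormalization of cochains}\label{s: renormalization}

From now on \(X\) is a rank one symmetric space of non compact type, of dimension \(n+1\geq3\), and \(S\) is its sphere at infinity. Let \({\bf G}\) be the identity component of its isometry group, and \(\Gamma\subset{\bf G}\) a torsion free uniform lattice. Let \(P=MAN\) be the stabilizer of a point of \(S\). A generator \(H\) of \(\mathfrak a\) defines a grading \(\g=\g_{-2}\oplus\cdots\oplus\g_2\) with \(\n=\g_1\oplus\g_2\), where \(\g_{\pm2}=0\) in the real case. We scale the metric of \(X\) so that \(|H|=1\).

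Each \(z\in X\) defines, equivariantly, a Riemannian metric \(|\cdot|_z\) on \(S\). For \(x\in S\), let \(\phi^x_t\) be the flow on \(X\) that moves points at unit speed away from \(x\), along the geodesics issued from \(x\). The grading gives, for \(t\geq0\) and \(\xi\in T_xS\),
\begin{equation}\label{eq: flow}
\norm{D\phi_t^x}\lesssim e^{2t},\qquad e^{-2t}|\xi|_z\lesssim|\xi|_{\phi^x_tz}\lesssim e^{-t}|\xi|_z .
\end{equation}

Lift to \(X\) a smooth triangulation of \(\Gamma\backslash X\). Let \(\mathcal C^k\) be the space of equivariant simplicial \(k\)-cochains with values in the smooth vector fields of \(S\). Let \(|c|_r\) be the supremum, over simplices \(\sigma\) and points of \(S\), of the operator norm of the \(r\)-th covariant derivative of \(c(\sigma)\), for the metric defined by the barycentre of \(\sigma\). Put \(\norm{c}_r=\sum_{j\leq r}|c|_j\).

\begin{proposition}\label{p: splitting}
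The space \(\delta\mathcal C^0\) is closed in \(\mathcal C^1\). If \(H^1(\mathcal C)=0\), there are linear maps \(\mathcal A:\mathcal C^1\to\mathcal C^0\) and \(\mathcal B:\mathcal C^2\to\mathcal C^1\), bounded for every norm \(\norm{\cdot}_r\) with \(r\geq7\), such that \(\delta\mathcal A+\mathcal B\delta=\mathrm{id}\).
\end{proposition}

\begin{proof}
Let \(W_\tau\) be the smooth Whitney forms of the triangulation \cite[IV.27]{Wh}. Each \(W_\tau\) is supported in the star of the simplex \(\tau\), and \(c\mapsto\sum c(\tau)W_\tau\) is an equivariant cochain map, right inverse to integration. For \(T>0\) define
\[ Rc(\sigma)(x)=\sum_\tau a_{\sigma\tau}(x)\,c(\tau)(x),\qquad a_{\sigma\tau}(x)=\int_\sigma(\phi^x_T)^*W_\tau .\]
The sum is finite, and its coefficients are smooth. The operator \(R\) commutes with \(\delta\). Cartan's formula gives \(\mathrm{id}-R=\delta K+K\delta\), where \(K\) has the same form as \(R\). In particular \(K\) is bounded for every \(\norm{\cdot}_r\).

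\vspace{0.2cm}

\noindent{\bf Claim --} \textit{For a suitable \(T\), we have \(\norm{Rc}_r\leq\frac12\norm{c}_r+C_r\norm{c}_{r-1}\) on \(\mathcal C^k\), for all \(k\leq2\) and \(r\geq7\).}

\begin{proof}
By \eqref{eq: flow}, \(\sum_\tau|a_{\sigma\tau}(x)|\lesssim e^{2kT}\). If \(a_{\sigma\tau}(x)\neq0\), then \(\tau\) is at a bounded distance from \(\phi^x_T\sigma\), so \eqref{eq: flow} compares the metrics of \(\sigma\) and \(\tau\) at \(x\). Differentiating the coefficients, or changing the connection, only produces terms of order \(<r\) in \(c\). Therefore
\[ |Rc|_r\leq C e^{2kT}e^{2T}(Ce^{-T})^r|c|_r+C_{r,T}\norm{c}_{r-1},\]
with \(C\geq1\) independent of \(r\) and \(T\). It suffices to take \(C^8e^{-T}\leq1/2\).
\end{proof}

By the Claim, Ascoli's theorem and \cite{He}, the essential spectral radius of \(R\) on the completion \(\mathcal C^k_r\) is at most \(1/2\). So the spectral projector \(\Pi\) of \(R\) at \(1\) has finite rank, and \(Q=(\mathrm{id}-R)^{-1}(\mathrm{id}-\Pi)\) is bounded. The resolvents for different \(r\) agree near infinity, hence near \(1\). Thus \(\Pi\) and \(Q\) do not depend on \(r\), and they preserve smooth cochains. They commute with \(\delta\), so that on \(\mathcal C^1\)
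\[ \mathrm{id}-\Pi=\delta KQ+KQ\delta .\]
Hence a cocycle \(c\) is a coboundary exactly when \(\Pi c\in\delta\Pi\mathcal C^0\), which is a closed condition. If \(H^1(\mathcal C)=0\), the finite dimensional complex \(\Pi\mathcal C^0\to\Pi\mathcal C^1\to\Pi\mathcal C^2\) is exact. Choose linear maps with \(\delta\mathcal A_0+\mathcal B_0\delta=\mathrm{id}\) on \(\Pi\mathcal C^1\), and put \(\mathcal A=KQ+\mathcal A_0\Pi\) and \(\mathcal B=KQ+\mathcal B_0\Pi\).
\end{proof}

\section{Vanishing of the first cohomology group}\label{s: vanishing}

In this section Lie algebras are complexified, and \(\mathfrak l=\mathfrak m\oplus\mathfrak a\). Choose a Cartan subalgebra of \(\mathfrak l\), and positive roots containing the roots of \(\n\). Let \(\rho\) be their half sum, and \(\theta\) the highest root.

Let \(U\) be the space of smooth vectors of an irreducible unitary representation of \({\bf G}\), and \(U_0\) its Harish-Chandra module. The Jacquet module \(J\) is the space of linear forms on \(U_0\) that vanish on \(\n^jU_0\) for some \(j\). We use three known facts.

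\begin{enumerate}
\item[(a)] The inclusion induces isomorphisms \(H_k(\n,U_0)\simeq H_k(\n,U)\). This is Casselman's comparison theorem \cite{HT, LLY}.
\item[(b)] These spaces are finite dimensional and dual to \(H^k(\n,J)\). The \(\g\)-module \(J\) has finite length, and its composition factors are simple highest weight modules \(L(\mu)\), with \(\mu\) dominant for \(\mathfrak l\). See \cite[\S2]{HS} and \cite[Chapter 4]{Wa}.
\item[(c)] If \(U\) is non trivial, all these \(\mu\) satisfy \(\mathrm{Re}\,\mu(H)<0\). Indeed, the eigenvalues \(s\) of \(H\) on \(U_0/\n U_0\) of least real part give the leading terms \(e^{-st}\) of the matrix coefficients \cite[\S6]{HS}, and matrix coefficients vanish at infinity \cite{HM}.
\end{enumerate}

\begin{proposition}\label{p: vanishing}
We have \(H^1(\mathcal C)=0\).
\end{proposition}

\begin{proof}
Since \(X\times S={\bf G}/M\), the equivariant differential forms on \(X\) with values in vector fields on \(S\) form the \(M\)-invariant part of the Chevalley--Eilenberg complex of \(\mathfrak a\oplus\n\), with coefficients in \(C^\infty(\Gamma\backslash{\bf G})\otimes\g/\mathfrak p\). A cocycle \(c\in\mathcal C^1\) gives the closed form \(\sum c(\tau)W_\tau\). Its expansion along the irreducible summands of \(L^2(\Gamma\backslash{\bf G})\) converges in the \(C^\infty\) topology. As \(\delta\mathcal C^0\) is closed, it is enough to prove that
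\[ H^1(\mathfrak a\oplus\n,U\otimes\g/\mathfrak p)^M=0\]
for every \(U\) as above. Suppose that this fails.

The module \(\g/\mathfrak p\) is filtered, with quotients dual to \(\g_1\) and \(\g_2\). By the Hochschild--Serre sequence, some irreducible \(\mathfrak l\)-submodule \(F\) of \(\n\) occurs in \(H^0(\n,U)\) or in \(H^1(\n,U)\). Let \(\beta\) be its highest weight. Since \(\dim\n=n\), Poincar\'e duality, (a) and (b) show that \(F^*\otimes\Lambda^n\n^*\) occurs in \(H^k(\n,L(\mu))\), for some \(k\geq n-1\) and some composition factor \(L(\mu)\) of \(J\). The highest weight \(\nu\) of \(F^*\otimes\Lambda^n\n^*\) satisfies
\[ \nu+\rho=-w_{\mathfrak l}(\beta+\rho),\]
where \(w_{\mathfrak l}\) is the longest element of the Weyl group of \(\mathfrak l\). For an integral weight \(\chi\), let \(\ell(\chi)\) be the number of positive roots \(\alpha\) with \((\chi+\rho,\alpha)<0\). Then \(\ell(\nu)\) is the number of roots \(\alpha\) of \(\n\) with \((\beta+\rho,\alpha)>0\).

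\vspace{0.2cm}

\noindent{\bf Claim --} \textit{The weights \(\mu+\rho\) and \(\nu+\rho\) are conjugate under the Weyl group, and \(\ell(\mu)\leq\ell(\nu)-k\).}

\begin{proof}
This is a standard argument, compare \cite[\S6.11]{Hu}. The module \(L(\mu)\) embeds in a dual generalized Verma module, which has no \(\n\)-cohomology in positive degrees. So \(F^*\otimes\Lambda^n\n^*\) occurs in \(H^{k-1}(\n,L(\mu_1))\), for a composition factor \(L(\mu_1)\) of the quotient. By the theorem of Bernstein--Gelfand--Gelfand \cite[\S5.1]{Hu}, \(\mu_1+\rho\) is obtained from \(\mu+\rho\) by one or more reflections, each of which subtracts a positive integer multiple of a positive root. After \(k\) steps we reach \(H^0(\n,L(\mu_k))\), so that \(\mu_k=\nu\). All the weights involved are thus integral, and each of these reflections strictly increases \(\ell\).
\end{proof}

Since \(|\beta+\rho|>|\rho|\), the Claim shows that \(U\) is non trivial. Assume first that \(n\geq3\). The table lists, in Bourbaki's notation, the simple roots \(\alpha\) of \(\n\) and the possible values of \(\beta\) other than \(\theta\).
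\[
\begin{array}{l|c|c|c|c}
X & \alpha & \theta(H) & \langle\theta,\alpha^\vee\rangle & \beta\neq\theta\\ \hline
\text{real }(B\text{ or }D) & \alpha_1 & 1 & 0 & \text{none}\\
\text{complex }(A_m) & \alpha_1,\ \alpha_m & 2 & 1 & \theta-\alpha_1,\ \theta-\alpha_m\\
\text{quaternionic }(C_{m+1}) & \alpha_2 & 2 & 0 & \varepsilon_1+\varepsilon_3\\
\text{octonionic }(F_4) & \alpha_4 & 2 & 0 & \alpha_1+2\alpha_2+3\alpha_3+\alpha_4
\end{array}
\]

If \(\beta=\theta\), then \(\ell(\nu)=n\) and \(\ell(\mu)\leq1\). So either \(\mu=\theta\), or \(\mu=\theta-(1+\langle\theta,\alpha^\vee\rangle)\alpha\) for a simple root \(\alpha\). This root belongs to \(\n\), because \(\mu\) is dominant for \(\mathfrak l\). As \(\alpha(H)=1\), the table gives \(\mu(H)\geq0\), contradicting (c).

If \(\beta\neq\theta\), then \(\beta+\rho\) is dominant and orthogonal to one of the listed roots \(\alpha\). Hence \(\ell(\nu)\leq n-1\) and \(\ell(\mu)=0\). So \(\mu=-w_0\beta\), where \(w_0\) is the longest element of the Weyl group. This is a positive root, and again \(\mu(H)\geq0\).

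If \(n=2\), then \({\bf G}=\mathrm{PSL}_2({\bf C})\), \(\g=\mathfrak{sl}_2\oplus\mathfrak{sl}_2\), and \(\beta\) is the positive root of one factor. By the Claim, the Casimir operator of this factor acts on \(U\) by a non zero scalar, and that of the other factor by zero. This is impossible, since in a unitary representation they are adjoint to each other.
\end{proof}

\section{Local rigidity}\label{s: local}

\begin{corollary}\label{c: local}
Let \(\Gamma\) be a uniform lattice of isometries of a rank one symmetric space of non compact type and of dimension at least \(3\), with sphere at infinity \(S\). Every homomorphism \(\Theta:\Gamma\to\mathrm{Diff}^\infty(S)\) which is sufficiently \(C^{10}\)-close to the standard action, on a finite generating set, is smoothly conjugate to it. If \(\Theta\) is analytic, so is the conjugacy.
\end{corollary}

\begin{proof}
We may assume that \(\Gamma\) is torsion free and contained in \({\bf G}\). Indeed, if \(\Theta\) is standard on a normal subgroup of finite index, then each \(\gamma^{-1}\Theta(\gamma)\) centralizes this subgroup. It fixes the dense set of its attracting fixed points, so it is the identity.

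Attach to each vertex \(z\) of the triangulation an element \(\gamma_z\in\Gamma\), with \(\gamma_{\gamma z}=\gamma\gamma_z\), and \(\gamma_{z_0}=e\) for a base vertex \(z_0\). For adjacent vertices put
\[ F(z,z')=\gamma_z\circ\Theta(\gamma_z^{-1}\gamma_{z'})\circ\gamma_{z'}^{-1}.\]
This family is equivariant under conjugation, and \(F(z,z')F(z',z'')=F(z,z'')\) on every triangle. Both properties persist when \(F\) is replaced by \(F^u(z,z')=u_zF(z,z')u_{z'}^{-1}\), for an equivariant family \((u_z)\) of diffeomorphisms. If \(F^u=\mathrm{id}\), then \(u_z\gamma_z\Theta(\gamma_z)^{-1}\) does not depend on \(z\). Comparing \(z_0\) with \(\gamma z_0\) gives \(\gamma u_{z_0}=u_{z_0}\Theta(\gamma)\). So it suffices to find such a family \(u\).

Orient the edges equivariantly, and write \(F(z,z')=\exp c(z,z')\), using the exponential map of the metric on \(S\) defined by the midpoint of the edge. This defines \(c\in\mathcal C^1\), with \(\norm{c}_{10}\) small. Put \(u_z=\exp(\mathcal Ac(z))\), using the metric defined by \(z\), and let \(c'\) be the cochain of \(F^u\).

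We use the usual estimates for composition and inversion. If the vector fields \(v_i\) are \(C^8\)-small, and \(\exp v\) is a product of three factors \((\exp v_i)^{\pm1}\), then
\[ \norm{v}_r\leq C_r\sum\norm{v_i}_r\quad(r\geq1),\qquad \norm{v-\sum\pm v_i}_7\lesssim\sum\norm{v_i}_8^2 .\]
The cocycle relation gives \(\norm{\delta c}_7\lesssim\norm{c}_8^2\). By Propositions \ref{p: splitting} and \ref{p: vanishing}, \(c-\delta\mathcal Ac=\mathcal B\delta c\). With the interpolation inequality, we obtain
\[ \norm{c'}_7\lesssim\norm{c}_8^2\lesssim\norm{c}_7^{4/3}\norm{c}_{10}^{2/3},\qquad \norm{c'}_r\leq C_r\norm{c}_r\quad(r\geq7).\]

Iterate the construction, to get cochains \(c_j\). Each norm \(\norm{c_j}_r\) grows at most exponentially in \(j\), and \(\norm{c_{j+1}}_7\leq C^{j+1}\norm{c_j}_7^{4/3}\). If \(\norm{c_0}_{10}\) is small enough, it follows that
\[ \norm{c_j}_7\leq(C'\norm{c_0}_7)^{(4/3)^j}.\]
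By interpolation \(\norm{c_j}_8\) stays small, so the iteration goes on, and \(c_j\) tends to \(0\) faster than any exponential in every \(C^r\) norm. The compositions of the successive families \(u\) therefore converge in the \(C^\infty\) topology, to diffeomorphisms that trivialize \(F\). Analyticity follows as in Corollary \ref{c: classification}.
\end{proof}

\begin{remark}
For real hyperbolic lattices, closeness in the \(C^1\) topology is enough. The perturbed action is still pinched expanding, and it is discrete on triples by Sullivan's stability theorem \cite{Su2}. So Corollary \ref{c: classification} and Mostow's theorem apply.
\end{remark}

\end{document}
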